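\documentclass[12pt,letterpaper]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[total={6.6in,9in},centering]{geometry}
\usepackage[colorlinks,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{example}{Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\Omega}
\newcommand{\Dc}{\overline{\Omega}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Lv}{\mathcal{L}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\title[Failure of the corona theorem]{Failure of the corona theorem on
pseudoconvex domains with real analytic boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
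Carleson's corona theorem says that, on the unit disc, every character of
the algebra of analytic Toeplitz operators is a limit of point evaluations
of the Berezin transform. We show that for every $n\geq 4$ the corona
theorem fails on a bounded pseudoconvex domain in $\C^n$ with real analytic
boundary, and so on a domain of finite type. The domain is a small
polynomial perturbation of a convex complex ellipsoid, and it is strongly
pseudoconvex except at one point. Given $p_0>2$, it can be chosen so that
the corona theorems for the Hardy space $H^p$ and the Bergman space $A^p$
also fail for all $p\geq p_0$. Both hold for $p=2$.
\end{abstract}
\maketitle

On a smooth bounded pseudoconvex domain of finite type, Toeplitz operators
with continuous symbols behave much as they do on the unit disc.
\v{C}u\v{c}kovi\'c and \c{S}ahuto\u{g}lu \cite{CS} proved that every
operator in the algebra they generate has a Berezin transform that is
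continuous up to the boundary, and that the boundary values determine the
essential norm (see also \cite{Tikaradze}). It is natural to ask whether
the analogy with the disc extends to symbols that are discontinuous at the
boundary, beginning with bounded holomorphic symbols. On the disc, the
study of the Berezin transform for such symbols \cite{AZ} relies on
Carleson's corona theorem \cite{Carleson}: bounded holomorphic functions
$f_1,\ldots,f_m$ with $\inf\sum|f_i|>0$ generate the unit ideal in
$H^\infty$. So the first question is whether the corona theorem holds on
domains of finite type.

Cole found a Riemann surface on which the corona theorem fails (see
\cite{Gamelin}), and Sibony \cite{Sibony75} found a pseudoconvex domain
with the same property. Examples with $C^\infty$-smooth boundary are due to
Sibony \cite{Sibony87} in $\C^3$ and to Forn{\ae}ss and Sibony \cite{FS} in
$\C^2$. They are assembled from infinitely many pieces that accumulate at a
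point of infinite type. As far as we know, no counterexample of finite type
has been found in any dimension.

The positive results concern weaker statements, in which one asks whether
$\sum f_iX=X$ for a space $X$ larger than $H^\infty$. This is true for the
Bergman space $A^2$ of any bounded pseudoconvex domain by Skoda's theorem
\cite{Skoda}. Andersson \cite{Andersson} proved it for the Hardy space
$H^2$ when there is a $C^2$ plurisubharmonic defining function. On strongly
pseudoconvex domains it holds for $H^p$ with $1\leq p<\infty$, and the
equation $f_1g_1+f_2g_2=1$ can be solved in $BMOA$
\cite{Varopoulos,Amar,AC}. Xing \cite{Xing} recently studied the $H^p$
problem on general $C^2$-smooth pseudoconvex domains and gave a
counterexample for $p>2$. It too has a point of infinite type.

We prove that finite type, and even real analyticity of the boundary, does
not imply the corona theorem (Theorem \ref{ThmCorona}). Nor does it imply
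the $H^p$ or the $A^p$ corona theorem for any $p>2$ (Theorem \ref{ThmHp}).

Several earlier ideas enter the construction. From Sibony's examples we
take the use of a Hartogs phenomenon for bounded functions, and the plan of
letting worse and worse slices converge to one boundary point. The new
difficulty is that our slices are defined by polynomials of one fixed
degree. We obtain them by twisting a trivial bundle over a curve with a
nontrivial $\dbar$-cohomology class, a device suggested by an example of
Grauert \cite[pp.~365--366]{Grauert}. Two recent papers exhibit other
pathologies on domains of finite type. Edigarian \cite{Edigarian} used a
fiber of a homogeneous cubic to show that invariant metrics need not be
comparable, and Du \cite{Du} showed that $\dbar$ need not be solvable in
$L^\infty$. The latter does not decide the corona problem, which involves
only very special forms. Our proofs use neither result.

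Section \ref{SecResults} contains the definitions and the statements, and
Section \ref{SecProofs} contains the proofs. In Section \ref{SecExample} we
show that the obstruction is already visible for linear fractional symbols.

\section{Preliminaries and Results}\label{SecResults}

Let $\D=\{\rho<0\}$ be a bounded domain in $\C^n$ with a smooth defining
function $\rho$. We write $H^\infty(\D)$ for the algebra of bounded
holomorphic functions, and $A(\Dc)$ for the subalgebra of functions
continuous on $\Dc$. For $1\leq p<\infty$, the Bergman space $A^p(\D)$
consists of the holomorphic functions in $L^p(\D)$. The Hardy space
$H^p(\D)$ consists of the holomorphic functions with
\[\|g\|_{H^p}^p=\sup_{0<t<t_*}\int_{\{\rho=-t\}}|g|^p\,dS<\infty,\]
where $t_*>0$ is small and fixed. Both are Banach spaces. A boundary point
is a peak point if some function in $A(\Dc)$ equals $1$ there and has
modulus less than $1$ on the rest of $\Dc$.

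Let $k_z$ be the normalized Bergman kernel. A bounded operator $T$ on
$A^2(\D)$ has the Berezin transform
$\widetilde T(z)=\langle Tk_z,k_z\rangle$. For $f\in H^\infty(\D)$ the
Toeplitz operator $T_f$ is multiplication by $f$, and
$\widetilde{T}_f=f$.

\begin{definition}
Two functions $f_1,f_2\in H^\infty(\D)$ form a \textit{corona pair} if
$\inf_{\D}(|f_1|+|f_2|)>0$.
\end{definition}

Recall that a bounded domain with real analytic boundary is of finite type
in the sense of D'Angelo \cite{DF,DAngelo}. Our main result is the
following.

\begin{theorem}\label{ThmCorona}
Let $n\geq4$. There exist a bounded pseudoconvex domain $\D\subset\C^n$
with real analytic boundary and a corona pair $f_1,f_2$ on $\D$ such that
the equation
\[f_1g_1+f_2g_2=1\]
has no solution $g_1,g_2\in H^\infty(\D)$. In fact, there is $\kappa>0$
such that $\dist(\cdot,b\D)^\kappa g_1$ is unbounded for every holomorphic
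solution. Moreover:
\begin{itemize}
\item[i.] $\D$ is star-shaped, and it has a polynomial defining function
that is plurisubharmonic near $\Dc$;
\item[ii.] at every boundary point but one, $\D$ is strongly pseudoconvex
and $f_1,f_2$ extend holomorphically across the boundary;
\item[iii.] every boundary point of $\D$ is a peak point.
\end{itemize}
\end{theorem}

The growth statement excludes solutions in the Bloch space, and therefore
in $BMOA$. The proof also shows that, in suitable affine coordinates, the
defining polynomial can be taken arbitrarily close to
$|w|^2+|z|^{2L+2}-1$, with the integer $L$ and the degree of the polynomial
fixed.

The same construction settles the weaker corona problems.

\begin{theorem}\label{ThmHp}
Let $n\geq4$ and $2<p_0<\infty$. The domain and the corona pair in Theorem
\ref{ThmCorona} can be chosen so that, for all $p_0\leq p<\infty$,
\[f_1A^p(\D)+f_2A^p(\D)\neq A^p(\D)\quad\text{and}\quad
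f_1H^p(\D)+f_2H^p(\D)\neq H^p(\D).\]
\end{theorem}

By the theorems of Skoda and Andersson quoted above, one cannot take
$p_0=2$. Our domain depends on $p_0$. The method does not apply to finite
type domains in $\C^2$ or $\C^3$, or to strongly pseudoconvex domains.

Since $\D$ is of finite type, the results of \cite{CS} on continuous
symbols hold on $\D$. For bounded holomorphic symbols we get the following
contrast.

\begin{corollary}\label{CorBerezin}
Let $\D,f_1,f_2$ be as in Theorem \ref{ThmHp}.
\begin{itemize}
\item[i.] The algebra $\{T_f:f\in H^\infty(\D)\}$ has a character outside
the weak-star closure of the functionals $T\mapsto\widetilde T(z)$,
$z\in\D$.
\item[ii.] The row operator
$(T_{f_1},T_{f_2}):A^p(\D)\oplus A^p(\D)\to A^p(\D)$, whose Berezin
transform $(f_1,f_2)$ is bounded away from zero, is surjective for $p=2$
and is not surjective for $p\geq p_0$.
\end{itemize}
\end{corollary}

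\section{Proofs of Theorems}\label{SecProofs}

We first describe the idea. The function
\[\Theta(y,u)=|1-yu|^2+|y-\overline u|^2\]
is plurisubharmonic on $\C^2$. It vanishes on the circle
$\{y=\overline u,\ |u|=1\}$, and it is at least $1$ where $u=0$. Consider
the domain $\{(y,u,W):\Theta(y,u)<\re W\}$. The function $1/u$ is
holomorphic on the slice $W=1/2$, but it has no holomorphic extension that
is independent of $y$. Indeed, the integral of such an extension against
$du$ over the circle would vanish for large $\re W$, and hence for all $W$.
We will add a fourth variable, running over an algebraic curve, which
forces bounded holomorphic functions to be almost independent of $y$.

For a $C^2$ function $\varphi$ and a vector $v$ we write
\[\partial\varphi(v)=\sum_i\varphi_{z_i}v_i,\qquad
\dbar\varphi(v)=\sum_i\varphi_{\overline z_i}\overline v_i,\qquad
\Lv\varphi(v)=\sum_{i,j}\varphi_{z_i\overline z_j}v_i\overline v_j.\]
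The letter $C$ denotes a positive constant that depends only on parameters
already fixed, and $A\approx B$ means $B/C\leq A\leq CB$.

Fix $n\geq4$, $p_0>2$, and an integer $k$ with
\begin{equation}\label{Eqk}
k(1-2/p_0)\geq10 .
\end{equation}
For $x=(x_1,x_2)\in\C^2$ put
\[q(x)=x_1(x_2^{k+1}-x_1^{k+1}),\qquad
Q(x)=x_2^k\,|x_1|^2\,(|x_2|^2-|x_1|^2)^{k+1}.\]
The polynomial $Q$ has degree $D=3k+4$. Let $q_i=\partial q/\partial x_i$.
For $a\neq0$ the curve $\Sigma_a=\{q=a\}$ is smooth by Euler's identity,
and
\[\vartheta=\frac{dx_2}{q_1}=-\frac{dx_1}{q_2}\]
is a holomorphic $1$-form on it.

With $t=x_1/x_2$ we have $q=x_2^{k+2}(t-t^{k+2})$ and
$q_1=x_2^{k+1}(1-(k+2)t^{k+1})$. The zeros of $t-t^{k+2}$ are simple. They
are $t_0=0$ and the roots of unity $t_1,\ldots,t_{k+1}$. Let $\psi_\ell$ be
the local inverse of $t\mapsto t-t^{k+2}$ with $\psi_\ell(0)=t_\ell$. We
fix $R\geq2$ so large that the following holds whenever $|a-1|\leq1/2$. The
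part of $\Sigma_a$ where $|x_2|\geq R/2$ consists of the $k+2$ disjoint
\textit{ends}
\[X_\ell(s,a)=\big(s\,\psi_\ell(as^{-k-2}),\,s\big),\qquad
|s|\geq R/2,\quad 0\leq\ell\leq k+1,\]
and on these ends
\begin{equation}\label{Eqq1}
|q_1(X_\ell(s,a))|\approx|s|^{k+1},\qquad
\left|\frac{s^{k+1}}{q_1(X_0(s,a))}-1\right|\leq\frac12 .
\end{equation}
The set $\{|q-1|\leq1/2,\ |x_2|\leq R\}$ is compact. Together with
\eqref{Eqq1}, this shows that $\vartheta$ is square integrable on
$\Sigma_1$.

Put $e_0=1$ and $e_\ell=0$ for $\ell\geq1$. The first lemma says that $Q$
is nearly holomorphic along these curves. It is close to $s^k$ on one end
and close to $0$ on the others.

\begin{lemma}\label{LemQ}
The polynomial $Q$ has the following properties.
\begin{itemize}
\item[i.] The function $Q(X_\ell(s,a))-e_\ell|a|^2s^k$ and its derivatives
of order at most two in $s,\overline s$ are bounded for $|s|\geq R/2$ and
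$|a-1|\leq1/2$.
\item[ii.] There is a positive integer $m$ such that, at every $x\in\C^2$
and for every unit vector $v$,
\[|\dbar Q(v)|+|\Lv Q(v)|\leq
C+C(1+|x|)^m\big(|q(x)-1|+|\partial q(v)|\big).\]
\end{itemize}
\end{lemma}

\begin{proof}
We have $Q=|q|^2x_2^k\chi(t)$, where
\[\chi(t)=\frac{(1-|t|^2)^{k+1}}{|1-t^{k+1}|^2}.\]
Near $t_\ell$, $\ell\geq1$, the derivatives of $\chi$ of order $i$ are
$O(|t-t_\ell|^{k-1-i})$. Hence $\chi$ extends to a $C^2$ function on $\C$,
and $\chi(t_\ell)=e_\ell$ for all $\ell$. The function in (i) equals
\[|a|^2s^k\big[\chi(\psi_\ell(as^{-k-2}))-\chi(\psi_\ell(0))\big].\]
The bracket and its derivatives of order at most two are $O(|s|^{-k-2})$.
This proves (i).

If $|q(x)-1|\geq1/2$, then (ii) holds because $Q$ is a polynomial. Suppose
that $a=q(x)$ satisfies $|a-1|<1/2$. By Euler's identity the vector
\[v'=v-\frac{\partial q(v)}{(k+2)a}\,x\]
is tangent to $\Sigma_a$ at $x$. Thus $\dbar Q(v')$ and $\Lv Q(v')$ depend
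only on the restriction of $Q$ to $\Sigma_a$. Using (i) on the ends and
compactness elsewhere, we get $|\dbar Q(v')|\leq C|v'|$ and
$|\Lv Q(v')|\leq C|v'|^2$. Now (ii) follows, because
$|v-v'|\leq|x||\partial q(v)|$ and the derivatives of $q$ and $Q$ grow
polynomially.
\end{proof}

Fix $N=3m+6D+5$. We write points of $\C^n$ as
$(z,w)\in\C^{n-1}\times\C$. For $w\neq0$ we use throughout the notation
\begin{equation}\label{EqCoord}
\zeta=\frac zw,\qquad x=\frac{(\zeta_1,\zeta_2)}{w^2},\qquad u=\zeta_3,
\qquad \zeta''=(\zeta_4,\ldots,\zeta_{n-1}).
\end{equation}
The variable $\zeta''$ is absent when $n=4$. Define
\[\sigma=\frac{q(x)-1}{w^N}+w^9Q(x),\qquad
\Psi(\zeta,w)=(1+|\sigma|^2)(1+|\zeta|^2)-4\re(\sigma u).\]
Expanding the squares gives
\begin{equation}\label{EqPsi}
\Psi=\Theta(\sigma,u)+(1+|\sigma|^2)(|\zeta|^2-|u|^2)\geq0 .
\end{equation}
Since $|\sigma u|^2-4|\sigma u|\geq-4$ and
$|\sigma|^2-4|\sigma u|\geq-4|u|^2$, we also have
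\begin{equation}\label{EqLower}
\Psi\geq|\sigma|^2+|\zeta|^2-3,\qquad \Psi\geq1-4|u|^2 .
\end{equation}

Although $\sigma$ is not holomorphic, $\Psi$ is strictly plurisubharmonic
in $\zeta$ on a large ball.

\begin{lemma}\label{LemPsh}
If $w\neq0$ is sufficiently small and $|\zeta|\leq1/|w|$, then the Levi
form of $\Psi(\cdot,w)$ at $\zeta$ satisfies
$\Lv\Psi(\xi)\geq\frac18|w|^2|\xi|^2$ for all $\xi\in\C^{n-1}$.
\end{lemma}

\begin{proof}
Let $|\xi|=1$. Put $\lambda=1/|w|$, $U=1+|\sigma|^2$, $V=1+|\zeta|^2$, and
\[\alpha=\partial\sigma(\xi),\qquad\beta=\dbar\sigma(\xi),\qquad
\gamma=\Lv\sigma(\xi),\]
where all derivatives are taken in $\zeta$. Then
\begin{align*}
\Lv\Psi(\xi)={}&V\big(|\alpha|^2+|\beta|^2+2\re(\overline\sigma\gamma)\big)
+U+2\re\big((\overline\sigma\alpha+\sigma\overline\beta)
\langle\zeta,\xi\rangle\big)-4\re(u\gamma+\xi_3\beta).
\end{align*}
We have
$2|\sigma||\alpha||\zeta|\leq(V-\frac12)|\alpha|^2+\frac{V-1}{V-1/2}|\sigma|^2$
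and $2|\zeta|\leq V$. Therefore
\begin{equation}\label{EqLevi}
\Lv\Psi(\xi)\geq\frac{|\alpha|^2}{2}+\frac{U}{2V}
-5V\sqrt U\,(|\beta|+|\gamma|).
\end{equation}

Let $v=(\xi_1,\xi_2)/w^2$. Then $|v|\leq\lambda^2$, $|x|\leq\lambda^3$,
$\beta=w^9\dbar Q(v)$, and $\gamma=w^9\Lv Q(v)$. Lemma \ref{LemQ}(ii),
rescaled to vectors of length at most $\lambda^2$, gives
\[|\beta|+|\gamma|\leq C\lambda^{-5}
+C\lambda^{3m}\big(|q(x)-1|+|\partial q(v)|\big).\]
From $q(x)-1=w^N(\sigma-w^9Q(x))$ and
$\partial q(v)=w^N(\alpha-w^9\partial Q(v))$ we get
\[|q(x)-1|+|\partial q(v)|\leq C\lambda^{3D-N}(\sqrt U+|\alpha|).\]
By the choice of $N$ it follows that
$|\beta|+|\gamma|\leq C\lambda^{-5}(\sqrt U+|\alpha|)$. Since
$V\leq2\lambda^2$, inequality \eqref{EqLevi} yields
\[\Lv\Psi(\xi)\geq\frac{|\alpha|^2}{2}+\frac{U}{4\lambda^2}
-C\lambda^{-3}(U+|\alpha|^2).\]
For large $\lambda$ the right side is at least $1/(8\lambda^2)$.
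\end{proof}

We can now define the domain. The function $\Psi(z/w,w)$ is a polynomial in
$z,\overline z,w^{\pm1},\overline w^{\pm1}$. Choose a positive integer
$L_0$ such that $|w|^{2L_0}\Psi(z/w,w)$ is a polynomial, and let
$L=2L_0+3$. Put $H(z,w)=|w|^{2L}\Psi(z/w,w)$ and, for $\ep>0$,
\[\rho(z,w)=|w-\ep|^2-\ep^2+|z|^{2L+2}+H(z,w),\qquad \D=\{\rho<0\}.\]

\begin{lemma}\label{LemDomain}
For all sufficiently small $\ep>0$, the set $\D$ is a bounded star-shaped
domain contained in $\{|z|<1\}$, and $d\rho\neq0$ on $b\D$. The polynomial
$\rho$ is plurisubharmonic near $\Dc$ and strictly plurisubharmonic at
every point of $\Dc\setminus\{0\}$. Every boundary point of $\D$ is a peak
point.
\end{lemma}

\begin{proof}
The polynomial $H$ is nonnegative and divisible by $|w|^{2L-2L_0}=|w|^{L+3}$.
So its second derivatives are $O(|w|^{L+1})$ for $|z|,|w|\leq1$. Let
$|z|\leq1$ and let $w\neq0$ be small. By Lemma \ref{LemPsh}, the Levi form
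of $|w|^2+H$ on a vector $(\xi,\eta)\in\C^{n-1}\times\C$ is at least
\[|\eta|^2+\tfrac18|w|^{2L}|\xi|^2-C|w|^{L+1}(|\xi||\eta|+|\eta|^2).\]
This is positive definite for $0<|w|\leq r_0$, where $r_0>0$ does not
depend on $\ep$. Hence $\rho$ is plurisubharmonic on
$\{|z|<1,\ |w|<r_0\}$, and strictly so where $w\neq0$. Since $H\geq0$, this
open set contains $\{\rho\leq0\}$ for small $\ep$, and the origin is the
only point of $\{\rho\leq0\}$ with $w=0$.

In the coordinates $\omega=1-w/\ep$ and $Z=\ep^{-1/(L+1)}z$ we have
\[\ep^{-2}\rho=\rho_0+\ep^{-2}H,\qquad \rho_0=|\omega|^2+|Z|^{2L+2}-1.\]
Here $\ep^{-2}H$ is a nonnegative polynomial of fixed degree whose
coefficients tend to $0$ with $\ep$. The derivative of $\rho_0$ along the
Euler vector field is at least $1$ where $\rho_0\geq-1/2$. So for small
$\ep$ every ray from $(Z,\omega)=(0,0)$ starts in $\D$ and meets
$\{\rho=0\}$ exactly once, transversally. This proves the first assertion.

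The function $(1+\omega)/2$ peaks at the point $(z,w)=0$. All other
boundary points are strongly pseudoconvex, and a strongly pseudoconvex
boundary point of a smooth bounded pseudoconvex domain is a peak point (see
\cite{Noell}).
\end{proof}

From now on $\ep$ is fixed, and we keep the notation $\omega=1-w/\ep$. Let
\[\Delta=\{|w-\ep|<\ep\},\qquad d(w)=\ep^2(1-|\omega|^2),\qquad
\tau(w)=\frac{d(w)}{|w|^{2L}}.\]
Every point of $\D$ has $w\in\Delta$, and
\begin{equation}\label{EqSlice}
-\frac{\rho}{|w|^{2L}}=\tau(w)-\Psi(\zeta,w)-|w|^2|\zeta|^{2L+2}.
\end{equation}
Thus $\Psi<\tau$ on $\D$, and \eqref{EqLower} shows that on $\D$
\begin{equation}\label{EqBounds}
|\sigma|^2+|\zeta|^2\leq\tau(w)+3,\qquad\text{and}\qquad
|u|\geq\tfrac14\ \text{ if }\ \tau(w)\leq\tfrac34 .
\end{equation}

On a small circle about $0$ the function $\tau$ takes the value $0$ as well
as values greater than $1$. Hence, for a large $j_0$ and all $j\geq j_0$,
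we can choose $w_j\in\Delta$ with
\[|w_j|=4^{-j},\qquad \tau(w_j)=\tfrac12 .\]
Put $\delta_j=|w_j|^{2L}$ and $\omega_j=1-w_j/\ep$, so that
$1-|\omega_j|^2=\delta_j/(2\ep^2)$. Let
\[b_j(w)=\frac{\omega_j-\omega}{1-\overline\omega_j\omega},\qquad
\phi_j(w)=\frac{1-|\omega_j|^2}{1-\overline\omega_j\omega}
=1-\overline\omega_jb_j(w).\]
On $\Delta$ we have $|\phi_j|\leq2$ and
\begin{equation}\label{EqMobius}
1-|b_j|^2=|\phi_j|^2\,\frac{d(w)}{d(w_j)}.
\end{equation}
Our corona pair is
\[f_1(z,w)=z_3\sum_{j\geq j_0}\frac{\phi_j(w)}{w_j},\qquad
f_2(z,w)=\prod_{j\geq j_0}\frac{|\omega_j|}{\omega_j}\,b_j(w).\]

\begin{lemma}\label{LemPair}
If $j_0$ is large, then $f_1,f_2$ form a corona pair on $\D$ and are
holomorphic near $\Dc\setminus\{0\}$. On $\D\cap\{w=w_j\}$ we have $f_2=0$
and $f_1=c_ju$, where the constants $c_j$ tend to $1$.
\end{lemma}

\begin{proof}
The sets $\Delta_j=\{w\in\Delta:|w-w_j|\leq|w_j|/2\}$ are pairwise
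disjoint. From $|1-\overline\omega_j\omega|\geq|\omega-\omega_j|$ and
\eqref{EqMobius} we get
\begin{equation}\label{EqFar}
|\phi_j/w_j|+(1-|b_j|)\leq C|w_j|^{2L-2}\quad\text{on }
\Delta\setminus\Delta_j .
\end{equation}
From $|1-\overline\omega_j\omega|\geq1-|\omega|$ we get
\begin{equation}\label{EqNear}
(1+\tau)|\phi_j|\leq C\quad\text{on }\Delta_j .
\end{equation}
Take $j_0$ so large that the right sides of \eqref{EqFar} have sum less
than $1/100$. The poles of $\phi_j$ and $b_j$ lie outside
$\overline\Delta$ and accumulate only at $w=0$, and
$\sum\delta_j/|w_j|<\infty$. So $f_1$ and $f_2$ are holomorphic near
$\Dc\setminus\{0\}$.

If $w\in\Delta_j$, the term $z_3\phi_j/w_j=(w/w_j)u\phi_j$ is bounded
independently of $j$, by \eqref{EqBounds} and \eqref{EqNear}. The terms
with $w\notin\Delta_j$ contribute at most $1/100$ in total. Hence $f_1$ is
bounded on $\D$, and clearly $|f_2|\leq1$.

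If $|b_j(w)|\geq1/10$ for all $j$, then $|f_2|\geq1/20$ by \eqref{EqFar}.
Suppose instead that $|b_j(w)|<1/10$ for some $j$. Then
$|\phi_j(w)|\geq9/10$ and $|w-w_j|\leq C\delta_j$, and \eqref{EqMobius}
gives $d(w)\leq\frac{100}{81}d(w_j)$. If $j_0$ is large, it follows that
$w\in\Delta_j$ and $\tau(w)\leq3/4$. By \eqref{EqBounds},
\begin{equation}\label{EqTerm}
|z_3\phi_j/w_j|\geq\tfrac12\cdot\tfrac14\cdot\tfrac9{10}
\quad\text{on }\D\cap\{|b_j|<1/10\}.
\end{equation}
So $|f_1|\geq1/10$ there, and $f_1,f_2$ form a corona pair. Finally,
$c_j=w_j\sum_i\phi_i(w_j)/w_i$ satisfies $|c_j-1|\leq|w_j|/100$.
\end{proof}

We need one estimate for the size of the slices
$\D_w=\{z:(z,w)\in\D\}$. Put $\nu=N+n+3$.

\begin{lemma}\label{LemVolume}
For all $w\in\Delta$, the volume of $\D_w$ is at most
$C(1+\tau(w))^{2\nu}|w|^{2\nu}$.
\end{lemma}

\begin{proof}
Since $\D$ is bounded, we may assume that $\lambda=1/|w|$ is large and that
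$\tau(w)\leq\lambda$. Put $r=(\tau(w)+3)^{1/2}$. On $\D_w$ we have
$|\sigma|,|\zeta|\leq r\leq\lambda$ and $|x|\leq\lambda^3$. So $a=q(x)$
satisfies $|a-1|\leq C\lambda^{3D-N}$. Write $x=a^{1/(k+2)}x'$ with
$x'\in\Sigma_1$, using the principal root. By homogeneity,
\[|Q(x)-Q(x')|\leq C|a-1|\lambda^{3D}\leq C.\]
For fixed $x'$, the inequality $|\sigma|\leq r$ therefore confines $a$ to
the disc with center $1-w^{N+9}Q(x')$ and radius $Cr|w|^N$. In the
coordinates $(a,x')$ we have
\[dx_1\wedge dx_2=a^{-k/(k+2)}\,da\wedge\vartheta(x'),\]
and $\vartheta$ is square integrable on $\Sigma_1$. So $x$ ranges over a
set of volume at most $Cr^2|w|^{2N}$. The variables $(u,\zeta'')$ range
over a set of volume at most $Cr^{2(n-3)}$. Passing from $(x,u,\zeta'')$ to
$z$ multiplies volumes by $|w|^{2(n+3)}$, and the lemma follows.
\end{proof}

We now magnify $\D$ near $w=w_j$. For each $j$ define an affine coordinate
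$W$ in the $w$-plane by
\[\omega=\omega_j\big(1-(1-|\omega_j|^2)(W-\tfrac12)\big).\]
Then $w=w_j$ corresponds to $W=1/2$, and $|dw/dW|\approx\delta_j$. For
bounded $W$ we have $1-|\omega|^2=(1-|\omega_j|^2)(2\re W+O(\delta_j))$.
Consequently
\begin{equation}\label{EqTau}
w/w_j\to1\quad\text{and}\quad\tau(w)\to\re W\qquad\text{as }j\to\infty,
\end{equation}
uniformly for $|W|\leq10$. Put
\[\D_j=\{(z,w):|W|<10,\ \rho(z,w)<-\delta_j/8\},\qquad
\mu_j=\delta_j^2|w_j|^{2\nu}.\]
Since $-\rho\leq d(w)$, Lemma \ref{LemVolume} and \eqref{EqTau} give, for
large $j$,
\begin{equation}\label{EqOmegaj}
\delta_j/8<-\rho<11\delta_j\ \text{ on }\D_j,\qquad
\operatorname{vol}(\D_j)\leq C\mu_j .
\end{equation}

By \eqref{EqBounds}, the function $1/u$ has modulus at most $4$ on
$\D\cap\{w=w_j\}$. The main step of the proof is to show that all its
holomorphic extensions are large.

\begin{proposition}\label{PropMain}
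There is an absolute constant $\theta>0$ with the following property. Let
$p_0\leq p<\infty$ and let $j$ be sufficiently large. If $g$ is holomorphic
on $\D_j$ and $g=c/u$ on $\D_j\cap\{w=w_j\}$ for some $c\in\C$, then
\[|c|\leq C|w_j|^\theta\,\|g\|_j,\qquad\text{where}\quad
\|g\|_j=\Big(\frac1{\mu_j}\int_{\D_j}|g|^p\Big)^{1/p}.\]
The constant $C$ does not depend on $j$, $g$, or $c$.
\end{proposition}

\begin{proof}
We may assume that $\|g\|_j<\infty$. Put $\lambda=1/|w_j|$. Let $\Pi$ be
the rectangle $\{1/4<\re W<9,\ |\im W|<1\}$, and let
\[K=\big\{(y,u,W):|y|\leq1,\ |u|\leq1,\ W\in\overline\Pi,\
\Theta(y,u)+\tfrac14\leq\re W\big\}.\]
In the variables $(y,u,W,\zeta'')$, let $K_\eta$ be the union of the closed
polydiscs of radius $\eta$ centered at points of $K\times\{0\}$. Fix
$\eta>0$ so small that
\begin{equation}\label{EqK}
|W|<10\quad\text{and}\quad
\Theta(y,u)+(1+|y|^2)|\zeta''|^2+\tfrac16\leq\re W\qquad
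\text{on }K_{2\eta}.
\end{equation}

\textit{Step 1: curves in $\D_j$.}
By \eqref{EqCoord}, a point $(z,w)$ is determined by $(x,u,W,\zeta'')$. Let
$(y,u,W,\zeta'')\in K_{2\eta}$, and suppose that $x$ has one of the two
forms
\begin{align}
&x\in\Sigma_{1+w^Ny},\qquad |x_2|\leq R,\label{EqCore}\\
&x=X_\ell\big(s,\,1+w^N(y-e_\ell w^9s^k)\big),\qquad
R/2\leq|s|\leq2\lambda.\label{EqEnds}
\end{align}
We claim that the corresponding point lies in $\D_j$ once $j$ is large.

In case \eqref{EqCore}, $x$ stays in a fixed compact set, so
$\sigma=y+O(\lambda^{-9})$. In case \eqref{EqEnds}, $a=q(x)$ satisfies
$|a-1|\leq C\lambda^{k-N}$. Since $N\geq2k$, Lemma \ref{LemQ}(i) gives
\[\sigma=y-e_\ell w^9s^k+w^9\big(e_\ell|a|^2s^k+O(1)\big)
=y+O(\lambda^{-9}).\]
In both cases $|x|\leq C\lambda$, so $|(\zeta_1,\zeta_2)|\leq C/\lambda$.
Now \eqref{EqPsi}, \eqref{EqSlice}, and \eqref{EqTau} show that, uniformly
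as $j\to\infty$,
\[-\rho/\delta_j=\re W-\Theta(y,u)-(1+|y|^2)|\zeta''|^2+o(1).\]
The claim follows from \eqref{EqK}.

\textit{Step 2: estimates on the ends.}
For each $\ell$, formula \eqref{EqEnds} defines an injective holomorphic
map $(s,y,u,W,\zeta'')\mapsto(z,w)$. Its Jacobian matrix is triangular in a
suitable ordering of the variables. The diagonal entries are $dw/dW$,
$\partial z_2/\partial s=w^3$, $\partial z_1/\partial y=w^{N+3}/q_1(x)$,
and $n-3$ entries equal to $w$. By \eqref{Eqq1}, the squared modulus of the
determinant is comparable to $\mu_j|s|^{-2k-2}$.

Let $R\leq|s|\leq\lambda$ and $(y,u,W,0)\in K_\eta$. We apply the sub-mean
value inequality to $|g|^p$ in these coordinates, on the polydisc of radius
$|s|/2$ in $s$ and radius $\eta$ in the other variables. Its image lies in
$\D_j$ by Step 1. At its center we obtain
\[|g|^p\leq\frac{C}{|s|^2}\cdot\frac{|s|^{2k+2}}{\mu_j}\int_{\D_j}|g|^p
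=C|s|^{2k}\|g\|_j^p .\]
From now on $\zeta''=0$. Let $\Phi_\ell(s,y)$ denote the value of
$g/q_1(x)$ at the point \eqref{EqEnds}; we suppress its dependence on $u$
and $W$. It is holomorphic in $(s,y,u,W)$, and in the range just considered
\begin{equation}\label{EqPhi}
|\Phi_\ell(s,y)|\leq C|s|^{2k/p-k-1}\|g\|_j .
\end{equation}
Put $J_\ell(y)=\int_{|s|=R}\Phi_\ell(s,y)\,ds$. Moving the contour to
$|s|=\lambda$ and using \eqref{Eqk}, we find
\begin{equation}\label{EqJ}
|J_\ell(y)|\leq C\lambda^{-k(1-2/p)}\|g\|_j\leq C\lambda^{-10}\|g\|_j,
\qquad 0\leq\ell\leq k+1 .
\end{equation}

\textit{Step 3: an average of $g$ that hardly depends on $y$.}
Define
\[F(y,u,W)=\frac1{2\pi i}\int_0^1\!\int_{|s|=R}
s^k\,\Phi_0(s,\,y+rw^9s^k)\,ds\,dr .\]
For large $j$ we have $|w|^9R^k<\eta/2$. So $F$ is holomorphic near $K$,
and \eqref{EqPhi} gives
\begin{equation}\label{EqF}
|F|\leq C\|g\|_j\quad\text{on }K.
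\end{equation}

Fix $(y,u,W)\in K$. By Step 1, the form $g\vartheta$ is holomorphic on the
compact bordered Riemann surface \eqref{EqCore}. Its integral over the
boundary is therefore zero. The boundary consists of the $k+2$ circles
$X_\ell(s,1+w^Ny)$, $|s|=R$. For $\ell\geq1$ these are the points
\eqref{EqEnds}. For $\ell=0$ they are the points \eqref{EqEnds} with $y$
replaced by $y+w^9s^k$. Hence
\[\int_{|s|=R}\Phi_0(s,y+w^9s^k)\,ds+\sum_{\ell=1}^{k+1}J_\ell(y)=0.\]
Combining this with the fundamental theorem of calculus in $r$, we get
\[2\pi i\,w^9\,\frac{\partial F}{\partial y}
=\int_{|s|=R}\big[\Phi_0(s,y+w^9s^k)-\Phi_0(s,y)\big]\,ds
=-\sum_{\ell=0}^{k+1}J_\ell(y).\]
By \eqref{EqJ},
\begin{equation}\label{EqFy}
\left|\frac{\partial F}{\partial y}\right|\leq C\lambda^{-1}\|g\|_j
\quad\text{on }K.
\end{equation}

\textit{Step 4: the Hartogs argument.}
If $|u|=1$ and $W\in\overline\Pi$, then $(\overline u,u,W)\in K$. So
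\[I(W)=\frac1{2\pi i}\int_{|u|=1}F(\overline u,u,W)\,du\]
is holomorphic near $\overline\Pi$, and $|I|\leq C\|g\|_j$ on
$\overline\Pi$ by \eqref{EqF}.

Let $W$ lie on the side $\re W=9$ of $\Pi$. Since $\Theta\leq8$ on the
closed unit bidisc, $(y,u,W)\in K$ whenever $|y|,|u|\leq1$. Cauchy's
theorem gives $\int_{|u|=1}F(0,u,W)\,du=0$, and \eqref{EqFy} bounds
$F(\overline u,u,W)-F(0,u,W)$. Hence $|I|\leq C\lambda^{-1}\|g\|_j$ on this
side. Let $\theta>0$ be the harmonic measure of this side in $\Pi$ at the
point $1/2$. The two constants theorem yields
\[|I(1/2)|\leq C\lambda^{-\theta}\|g\|_j .\]

On the other hand, $g=c/u$ when $W=1/2$. By the definitions of $F$ and $I$,
the number $I(1/2)$ is then $c$ times an average of values of
$s^{k+1}/q_1(X_0(s,a))$, taken with respect to the probability measure
$\frac{ds}{2\pi is}\,dr\,\frac{du}{2\pi iu}$. By \eqref{Eqq1} this average
is within $1/2$ of $1$. So $|I(1/2)|\geq|c|/2$, and the proof is complete.
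\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmCorona}]
Lemmas \ref{LemDomain} and \ref{LemPair} show that $\D$ is a bounded
pseudoconvex domain with real analytic boundary, that $f_1,f_2$ form a
corona pair, and that (i)--(iii) hold. Let $g_1,g_2$ be holomorphic on $\D$
with $f_1g_1+f_2g_2=1$. Then $g_1=1/(c_ju)$ on $\D\cap\{w=w_j\}$.
Proposition \ref{PropMain} with $p=p_0$, together with \eqref{EqOmegaj},
gives
\[\sup_{\D_j}|g_1|\geq C^{-1}|w_j|^{-\theta}
=C^{-1}\delta_j^{-\theta/(2L)}\]
for all large $j$. On $\D_j$ we have
$\dist(\cdot,b\D)\approx-\rho\approx\delta_j$. Hence
$\dist(\cdot,b\D)^\kappa g_1$ is unbounded whenever
$0\leq\kappa<\theta/(2L)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmHp}]
Fix $p_0\leq p<\infty$ and put $h_j=\phi_j^{2\nu+4}$. This function is
holomorphic near $\Dc$, and $h_j(w_j)=1$. We first show that
\begin{equation}\label{EqTest}
\|h_j\|_{A^p}^p\leq C\mu_j,\qquad \|h_j\|_{H^p}^p\leq C\mu_j/\delta_j .
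\end{equation}
Since $|\phi_j|\leq2$, we have $|h_j|^p\leq C|\phi_j|^{2\nu+4}$. By Lemma
\ref{LemVolume} and \eqref{EqNear}, the part of $\D$ over $\Delta_j$
contributes to $\int_\D|h_j|^p$ at most
\[C|w_j|^{2\nu}\int_\Delta|\phi_j|^4\leq C|w_j|^{2\nu}\delta_j^2=C\mu_j .\]
By \eqref{EqFar}, the rest of $\D$ contributes at most
$C|w_j|^{(2L-1)(2\nu+4)}\leq C\mu_j$. This proves the first inequality in
\eqref{EqTest}.

For the second, note that $|\phi_j'|\leq C|\phi_j|/\delta_j$ on $\Delta$.
We apply the divergence theorem to $|h_j|^p\nabla\rho$ on $\{\rho<-t\}$.
Uniformly for $0<t<t_*$, it gives
\[\int_{\{\rho=-t\}}|h_j|^p\,dS
\leq C\int_\D\big(|h_j|^p+\big|\nabla|h_j|^p\big|\big)
\leq\frac{C}{\delta_j}\int_\D|h_j|^p .\]
This proves \eqref{EqTest}.

Let $X$ be $A^p(\D)$ or $H^p(\D)$, and suppose that $f_1X+f_2X=X$. By the
open mapping theorem there are $g_{1,j},g_{2,j}\in X$ with
\[f_1g_{1,j}+f_2g_{2,j}=h_j,\qquad\|g_{1,j}\|_X\leq C\|h_j\|_X .\]
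If $X=A^p(\D)$, then \eqref{EqTest} gives
$\int_{\D_j}|g_{1,j}|^p\leq C\mu_j$. If $X=H^p(\D)$, then the coarea
formula, \eqref{EqOmegaj}, and \eqref{EqTest} give
\[\int_{\D_j}|g_{1,j}|^p\leq C\delta_j\|g_{1,j}\|_{H^p}^p\leq C\mu_j\]
for large $j$. In both cases $\|g_{1,j}\|_j\leq C$. But $g_{1,j}=1/(c_ju)$
on $\D\cap\{w=w_j\}$, so Proposition \ref{PropMain} implies
$1/|c_j|\leq C|w_j|^\theta$. This contradicts $c_j\to1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorBerezin}]
The map $f\mapsto T_f$ identifies $H^\infty(\D)$ with the algebra in (i).
By Theorem \ref{ThmCorona}, some maximal ideal contains both $T_{f_1}$ and
$T_{f_2}$. The corresponding character vanishes on both operators, while
$|\widetilde T_{f_1}|+|\widetilde T_{f_2}|$ is bounded below on $\D$. This
proves (i).

For (ii) we use the following case of Skoda's theorem \cite{Skoda}. Let
$f=(f_1,f_2)$ and $h$ be holomorphic on a pseudoconvex domain, with
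$\int|h|^2|f|^{-6}<\infty$. Then $h=f_1g_1+f_2g_2$ for some holomorphic
$g=(g_1,g_2)$ with $\int|g|^2|f|^{-4}<\infty$. Since $|f|\approx1$ on $\D$,
the row operator is surjective for $p=2$. The assertion for $p\geq p_0$ is
contained in Theorem \ref{ThmHp}.
\end{proof}

\section{An Example}\label{SecExample}

The functions $f_1$ and $f_2$ are discontinuous at the origin. For data
holomorphic near $\Dc$ the corona equation is solvable. The following
example shows that it is not solvable with uniform bounds, even for linear
fractional data.

\begin{example}
Let $\D$ be the domain constructed above, and put
\[f_{1,j}=\frac{1-|\omega_j|^2}{w_j}\cdot
\frac{z_3}{1-\overline\omega_j\omega},\qquad
f_{2,j}=\frac{\omega_j-\omega}{1-\overline\omega_j\omega}.\]
These functions are holomorphic near $\Dc$. So their Toeplitz operators
belong to the algebra studied in \cite{CS}. By \eqref{EqBounds},
\eqref{EqFar}, \eqref{EqNear}, and \eqref{EqTerm},
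\[\tfrac1{10}\leq|f_{1,j}|+|f_{2,j}|\leq C\quad\text{on }\Dc,\]
with $C$ independent of $j$. The sets $\{\rho<t\}$ with $t>0$ small form a
basis of pseudoconvex neighborhoods of $\Dc$. Hence Cartan's Theorem B
provides functions $g_1,g_2$, holomorphic near $\Dc$, with
\[f_{1,j}g_1+f_{2,j}g_2=1 .\]

Now let $g_1,g_2$ be any holomorphic solution of this equation on the
smaller domain $G_j=\{\rho<-\delta_j/8\}$, which contains $\D_j$. Then
$g_1=1/u$ where $w=w_j$. For large $j$, Proposition \ref{PropMain} and
\eqref{EqOmegaj} give
\[\sup_{G_j}|g_1|\geq C^{-1}4^{j\theta}.\]
In particular, the norms of the solutions on $\D$ tend to infinity with
$j$.

By Lemma \ref{LemDomain}, the domains $G_j$ are strongly pseudoconvex for
large $j$. They are sublevel sets of one polynomial, and they converge
smoothly to $\D$. So if the corona theorem holds on strongly pseudoconvex
domains in $\C^n$, $n\geq4$, then along this family its constants grow at
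least like a negative power of $\delta_j$.
\end{example}

\end{document}
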